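\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\op}{\mathrm{op}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\title{Topological entropy of random neural networks in continuous time\\ and stability of their mean-field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The network of Sompolinsky, Crisanti and Sommers is a system of $N$ differential equations with frozen Gaussian couplings and no noise. We prove that it is chaotic for all gains in an interval above the critical one: with probability tending to one, its topological entropy is at least a positive power of $N$. The orbits we construct keep the predicted autocorrelation for all time, and expand at least at the predicted rate. The same holds at every gain for which the stationary mean-field solution is linearly stable, a condition which we verify near the transition.
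\end{abstract}

\section*{Introduction}

Is a large random system of differential equations chaotic? In 1988, H.~Sompolinsky, A.~Crisanti and H.-J.~Sommers \cite{SCS} studied this question for
\begin{equation}\label{scs}
\dot x_i=-x_i+g\sum_{j=1}^N J_{ij}\tanh x_j,\qquad 1\le i\le N,
\end{equation}
where the $J_{ij}$ are independent centred Gaussian variables of variance $1/N$. They predicted chaos for $g>1$, and computed an autocorrelation function $\Delta$ and a Lyapunov exponent $\lambda>0$, see also \cite{CS}. The Lyapunov spectrum has since been studied numerically \cite{EWA} and by large $N$ methods \cite{Cl,WD}, and equilibria have been counted on average \cite{WT}. Mean-field limits of such networks are proved in \cite{BG,CT}, with noise and on bounded time intervals; see \cite{To} for a recent account. These results let $N$ grow before time does. They do not exclude that a given finite network has trivial dynamics after a transient, and we know of no proof that the flow (\ref{scs}) is chaotic for typical $J$.

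Our aim is to give one. The flow $\Theta^t$ of (\ref{scs}) has a compact global attractor, and we denote by $h_{\rm top}$ the topological entropy of $\Theta^1$ on it. An event holds \emph{with high probability} if its probability tends to one as $N\to\infty$.

\begin{Theorem}\label{one}
There exists $g_0>1$ such that for every $g\in\,]1,g_0[$ there is $\kappa>0$ for which, with high probability,
$$(\lambda-o(1))N^\kappa\le h_{\rm top}\le 3gN.$$
\end{Theorem}

Theorem \ref{one} follows from a more precise statement, according to which the mean-field predictions persist for infinite time on a large set. Let $s_k$ denote the $k$-th largest singular value.

\begin{Theorem}\label{two}
Under the hypotheses of Theorem \ref{one}, with high probability there is a set of initial conditions of Hausdorff dimension at least $N-1$ whose orbits satisfy
$$\Big|\frac1N\sum_ix_i(t)x_i(t')-\Delta(t-t')\Big|\le\frac1{\log N}$$
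for all $t,t'\ge0$ with $|t-t'|\le\log N$, and
$$\liminf_{t\to\infty}\frac1t\log s_{\lceil N^\kappa\rceil}\big(D\Theta^t(x(0))\big)\ge\lambda-\frac1{\log N}.$$
\end{Theorem}

After a long time, the state of the network depends on $J$ in an uncontrolled way. We therefore follow short analytic arcs, which we rescale periodically in the spirit of Y.~Yomdin \cite{Yo}, and prove estimates for all arcs at once. Arcs have few parameters. As a consequence, on the orbits of any of them, $J$ acts like a typical Gaussian matrix up to an error of controlled Hilbert--Schmidt norm. Once the arc has been stretched into many nearly orthogonal pieces, this error can disturb only a few of them. An undisturbed piece provides the next arc.

Why do the errors not accumulate? In continuous time the mean-field equations involve two times and an unbounded memory, so this is a question of stability. We reduce it to a spectral condition (S) on an ordinary differential equation, see \S\ref{notations}, and prove:

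\begin{Theorem}\label{three}
There exists $g_0>1$ such that {\rm(S)} holds for every $g\in\,]1,g_0[$.
\end{Theorem}

This is the only place where $g$ has to be close to $1$. We expect (S) to hold for all $g>1$, but do not prove it. Nor do we prove that the entropy is of order $N$, or that chaos occurs on a set of positive Lebesgue measure.

The first section is devoted to Theorems \ref{one} and \ref{two}. The second one, which is deterministic and does not use the proofs of the first, treats the mean-field equations and Theorem \ref{three}.

\tableofcontents

\section{Topological entropy of random networks}

\subsection{Notations}\label{notations}

Set $\varphi=g\tanh$, with $g>1$. Let $\cZ,\cZ'$ be centred jointly Gaussian variables of variance $q$ and covariance $c$, and
$$F(c)=\E\,\varphi(\cZ)\varphi(\cZ')=\sum_{j\text{ odd}}f_jc^j,\qquad f_j=(\E\varphi^{(j)}(\cZ))^2/j!.$$
The ratio of $\int_0^qF=g^2\operatorname{Var}\log\cosh\cZ$ to $q^2/2$ equals $g^2(1-2q+O(q^2))$ near $0$ and tends to $0$ at infinity. We fix the smallest $q>0$ for which it equals $1$. Then $\alpha=\E\varphi'(\cZ)=\sqrt{f_1}$ is less than $1$, and the equation
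$$\Delta-\Delta''=F(\Delta),\qquad\Delta(0)=q,$$
has an even positive solution, comparable to $e^{-\varepsilon|\tau|}$ with $\varepsilon=\sqrt{1-\alpha^2}$. Taking $c=\Delta(\tau)$, we set
$$U(\tau)=\E\,\varphi'(\cZ)\varphi'(\cZ'),\qquad W(\tau)=-\E\,\varphi''(\cZ)\varphi(\cZ'),\qquad H=-\partial_\tau^2+1-U.$$
Both $U-\alpha^2$ and $W$ are $O(\Delta)$. Since $H\Delta'=0$ and $\Delta'$ has one zero, $H$ has exactly one negative eigenvalue. We write it $1-(1+\lambda)^2$ with $\lambda>0$, and denote by $\psi>0$ its eigenfunction with $\psi(0)=1$. It is $O(\Delta)$. The objects $\Delta$, $H$ and $\lambda$ are those of \cite{SCS,CS}. Our stability condition is the following.

\medskip\noindent
(S) \emph{For every complex $p$ with $\Re p\ge0$, the equation
$$(H+p^2+2p)v=-v(0)\,W(\tau)\cosh p\tau$$
has no nonzero even solution with $v=O(e^{|\tau|\Re p})$.}
\medskip

We equip $\R^N$ with $\langle x,y\rangle=\frac1N\sum x_iy_i$ and the associated norm $\|\cdot\|$. Functions and products act coordinatewise, and $\Pi_S$ is the projection on a set $S$ of coordinates. The size $|\cdot|$ of a $2\times2$ matrix is its largest entry in absolute value. We set
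\begin{gather*}
L=\log N,\quad\delta=N^{-1/20},\quad M=\lceil\delta^{-3}\rceil,\quad n=\lfloor N^{2/3}\rfloor,\\
k=\lceil N^\kappa\rceil,\quad\rho=kL^2,\quad\ell=N^{-2A},\quad T=KL.
\end{gather*}
Here $\kappa\le1/300$ is small, $A$ is large, and then $K$ is large, all depending on $g$ only. Constants $C,c>0$ do not depend on $N$, $A$ or $K$, while the symbols $O$ and $o$ may depend on $A$ and $K$. A path is \emph{bounded} if its norm is at most such a constant $C$. We always assume $N$ large and $\|J\|\le3$, so that the ball $\|x\|\le3g$ is forward invariant.

A \emph{track} is a solution $X=(X_1,X_2)=(x,w)$, for $t\ge0$ and with $\|x\|\le3g$, of
$$\dot X=-\Lambda X+J\Phi(X),\qquad\Lambda=\diag(1,1+\lambda),\qquad\Phi(x,w)=(\varphi(x),\varphi'(x)w).$$
Thus $x$ solves (\ref{scs}) and $e^{\lambda t}w$ solves its linearization. By Gronwall's lemma, $X(t)$ depends on bounded initial data with Lipschitz constant $C\sqrt Ne^{Ct}$. We have
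$$X(t)=e^{-\Lambda t}X(0)+JP(t),\qquad\text{where }P(t)=\int_0^te^{-\Lambda(t-u)}\Phi(X(u))\,du.$$

For two tracks $X,X'$, possibly equal, let $Q_{ab}(t,t')=\langle X_a(t),X'_b(t')\rangle$. Let $\cF_{ab}(t,t')=\E\,\Phi_a(\cZ)\Phi_b(\cZ')$, where $(\cZ,\cZ')$ is now the centred Gaussian vector of $\R^4$ whose covariance is the Gram matrix of $(X(t),X'(t'))$. By Gaussian interpolation, $\cF$ is a smooth function of this Gram matrix. The mean-field equation reads $Q=\cK\cF$, where
$$\cK\cF(t,t')=\int_0^t\!\!\int_0^{t'}e^{-\Lambda(t-u)}\cF(u,u')e^{-\Lambda(t'-u')}\,du'du.$$
The \emph{defect} of the pair is $|Q-\cK\cF|+|Q-\langle P(t),P'(t')\rangle|$. Functions of $\tau$ are viewed as functions of $(t,t')$ through $\tau=t-t'$. We write $t\wedge t'$ and $t\vee t'$ for the minimum and the maximum, and set
$$\cP(t_1,t_2)=\{t\wedge t'\le t_1\}\cup\{t\vee t'\le t_2\}.$$

An \emph{arc} is a holomorphic family of points $x_s\in\mathbb C^N$ and linear maps $V_s:\mathbb C^k\to\mathbb C^N$, defined for $|s|<N^A$ and real for real $s$, such that
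$$\|x_0\|\le2g,\qquad\|V_s\|\le N,\qquad\partial_sx_s=\ell\,V_s\mathbf e_1.$$
Its tracks are those starting from $(x_s,V_s\xi)$, with $s\in[-1,1]$ and $\xi$ a unit vector of $\R^k$. We write them $(x_s(t),V_s(t)\xi)$.

The arc is \emph{regular} if each of its tracks satisfies $|Q-\diag(\Delta,\psi)|\le L^{-3}$ on $[0,T]^2$, and each pair of its tracks has defect at most $\delta$ on $[L,T]^2$. It is \emph{extendable} on an interval $I\subset[-1,1]$ of length $1/M$ if its tracks with $s\in I$ satisfy:
\begin{itemize}
\item[(E1)] each one is bounded on $[0,3T]$, with $|Q_{11}-\Delta|\le1/L$ on $[0,3T]^2$;
\item[(E2)] for each one, there is $a\in[\frac12,2]$ with $|Q-\diag(\Delta,a\psi)|\le L^{-7/2}$ on $[2T,3T]^2$;
\item[(E3)] each pair has defect at most $\delta/5$ on $[2T,3T]^2$.
\end{itemize}

\subsection{Statement of the results}

\begin{Theorem}\label{four}
The conclusions of Theorems \ref{one} and \ref{two} hold for every $g>1$ satisfying {\rm(S)}.
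\end{Theorem}

We assume (S) from now on, except in \S\ref{near}. We use three properties of the mean-field equation, proved in \S\ref{mf}. They hold for all sufficiently small constants $\gamma>0$ and then $\eta_0>0$. Given $\eta$ and $t_1$, set
\begin{equation}\label{omega}
\omega(t,t')=\eta+e^{-\gamma(t\wedge t'-t_1)}.
\end{equation}

\begin{Proposition}\label{single}
{\rm(a)} Let $t_-\le t_1\le t_2\le t_+$ and $e^{-\gamma(t_2-t_1)}\le\eta\le\eta_0$. Let $x$ be a bounded path on $[t_-,t_+]$, continuous after $t_2$. Assume that $|Q_{11}-\Delta|\le\eta$ on $\cP(t_1,t_2)$ and that $|Q_{11}-(\cK\cF)_{11}|\le\eta$ elsewhere, the integrals starting from $t_-$. Then $|Q_{11}-\Delta|\le C\eta$ everywhere.

{\rm(b)} Assume that a bounded track has $|Q_{11}-\Delta|\le\eta_0$ and defect at most $\eta$ on $[t_1,t_+]^2$. Then on this square
$$|Q-\diag(\Delta,a(t\vee t')\psi)|\le C\omega,$$
for a function $a$ such that $|a'(t)|\le C\omega(t,t)$.
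\end{Proposition}

\begin{Proposition}\label{far}
We have $|\cF_{11}|\le\alpha|Q_{11}|$ wherever $|Q_{11}|\le\eta_0$ and both $\|x(t)\|^2$ and $\|x'(t')\|^2$ are within $\eta_0$ of $q$.

Consider two bounded tracks whose own Gram matrices stay within $\eta_0$ of $\diag(q,1)$ at each time. If the pair has $|Q_{11}|\le\eta_0$ and defect at most $\eta$ on $[t_1,t_+]^2$, then $|Q|\le C\omega$ there.
\end{Proposition}

\begin{Proposition}\label{split}
Consider two tracks of a regular arc, with parameters $s,s'$, and let $d(t)=\ell|s-s'|e^{\lambda t}$. On $[0,T]^2$ we have
$$|Q|\le C\delta+C\,d(t\wedge t')^{-c},$$
with $c$ independent of $\kappa$. Moreover, for every fixed $\eta>0$, we have $|Q_{11}|\le\eta$ as soon as $d(t\vee t')$ exceeds a constant depending on $\eta$.
\end{Proposition}

\subsection{Comparison with a typical Gaussian matrix}

Call a linear map $G$ from a Euclidean space to $\R^N$ \emph{normal} if, for all $y_1,\dots,y_4$ of norm at most a large fixed constant,
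$$\Big|\frac1N\sum_ih\big((Gy_1)_i,\dots,(Gy_4)_i\big)-\E h\Big|\le\delta^3\qquad\text{and}\qquad\|(|Gy_1|-L)_+\|\le\delta^3.$$
The expectation refers to the centred Gaussian vector whose covariance is the Gram matrix of the $y_j$. The function $h$ runs over the finitely many products $h_1(z_1,z_2)h_2(z_3,z_4)$, each factor being $1$, a coordinate, or an entry of $\Phi$ or $D\Phi$. In particular
\begin{equation}\label{flat}
\|G\|\le2,\qquad\text{and}\qquad\|\Pi_SG\|\le L/\sqrt k+\delta^3\ \text{ if }|S|\le N/k.
\end{equation}

\begin{Lemma}\label{normal}
An $N\times n$ matrix with independent standard Gaussian entries is normal with probability at least $1-e^{-n}$.
\end{Lemma}
\begin{proof}
We have $|h|+|\nabla h|\le C(1+|z|^2)$. For fixed $y_j$, Bernstein's inequality and Gaussian concentration give the two bounds, with $\delta^3/2$, outside probability $e^{-cN\delta^6}$. Since $N\delta^6=N^{7/10}\gg nL$, they hold on an $N^{-5}$-net. They extend to all $y_j$ when $\|G\|\le2$, which fails with probability at most $e^{-cN}$.
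\end{proof}

For $Z,e\in\R^2$ and $\hat Z=(|Z_2|-L)_+$, Taylor's formula gives
\begin{equation}\label{taylor}
\begin{aligned}
|\Phi(Z+e)-\Phi(Z)|&\le CL|e|+C\hat Z,\\
|\Phi(Z+e)-\Phi(Z)-D\Phi(Z)e|&\le CL|e|^2+C\hat Z|e|.
\end{aligned}
\end{equation}

\begin{Lemma}\label{defect}
Let $\Pi$ be an orthogonal projection of $\R^N$ and $G$ be normal on its image. Assume that two bounded tracks satisfy $\|P-\Pi P\|\le1/N$ and $\|X-G\Pi P\|\le\eta\le1$ on $[t_0,t_+]$. Then their defect on $[t_0,t_+]^2$ is at most $C(L\eta+\delta^3+e^{-(t\wedge t'-t_0)})$.
\end{Lemma}
\begin{proof}
By normality, the Gram matrices of the $X$'s and of the $P$'s differ by at most $C(\eta+\delta^3)$. By normality and (\ref{taylor}), $\langle\Phi(X(u)),\Phi(X'(u'))\rangle$ is within $C(L\eta+\delta^3)$ of $\cF(u,u')$ for $u,u'\ge t_0$. Finally, $\langle P,P'\rangle=\cK\langle\Phi(X),\Phi(X')\rangle$.
\end{proof}

\begin{Proposition}\label{model}
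With high probability, the following holds for every arc and every choice of $2M$ of its tracks with $\|w(0)\|\le2$. There are an orthogonal projection $\Pi$ of rank $n$ and a normal map $G$ on its image such that $\|P(t)-\Pi P(t)\|\le1/N$ for these tracks and $t\le3T$, and such that
$$E=(J-G)\Pi\qquad\text{satisfies}\qquad\|E\|_{\rm HS}^2\le\rho.$$
\end{Proposition}
\begin{proof}
First fix $2M$ initial conditions, independent of $J$. The coordinates of $\dot x$ are $O(\sqrt N)$, so tracks are holomorphic in time on discs of radius $cN^{-1/2}$, where their norm is $N^{O(1)}$. Integrate the equation
$$\dot P=-\Lambda P+\Phi(e^{-\Lambda t}X(0)+JP)$$
by Taylor's method, with order $\lceil L^2\rceil$ and step half this radius. The error up to time $O(T)$ is smaller than any power of $1/N$. This algorithm uses $J$ only by applying it to the successive Taylor coefficients of $P$. There are $MN^{1/2}L^{O(1)}\le n/2$ of them, and the approximate solutions lie in their span.

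Orthonormalize these vectors as they appear, and complete the list to $u_1,\dots,u_n$. Each $u_j$ is a function of $Ju_1,\dots,Ju_{j-1}$. The $Ju_j$ are therefore independent standard Gaussian vectors; this is the conditioning argument of \cite{Bo,BM}. By Lemma \ref{normal} and the Gaussian isoperimetric inequality \cite{Bor}, outside probability $e^{-\rho N/2}$ the matrix $(Ju_j)_j$ is within Euclidean distance $\sqrt{\rho N}$ of a normal one. This defines $G$, with $\sum_j\|Ju_j-Gu_j\|^2\le\rho$.

It suffices to have this for a net of initial conditions of mesh $N^{-B}$, where $B$ depends on $K$. By Cauchy's estimates, the initial conditions of the tracks of an arc lie within $N^{-2B}$ of a subspace of dimension $O(k)$. The net can thus be chosen with $\exp O(NkL)$ elements, and $NkL=o(\rho N)$.
\end{proof}

\begin{Lemma}\label{powers}
Fix $\beta>1$. With high probability $\|J\|\le3$ and, for all $j\ge1$ and all $S,S'$ of cardinality at most $N/k$,
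$$\|J^j\|\le C_\beta\beta^j\qquad\text{and}\qquad\|\Pi_SJ^j\Pi_{S'}\|\le4^jL/\sqrt k.$$
\end{Lemma}
\begin{proof}
By \cite{BY}, $\|J^j\|\le j+2$ with high probability for each fixed $j$. Submultiplicativity gives the first bound. The second one is trivial for $j\ge L$. For $j\le L$, fix unit vectors $u,v$ and orthonormalize $v,Jv,\dots,J^{j-1}v$ into $u_1,\dots,u_j$. Then
$$|\langle u,J^jv\rangle|\le3^{j-1}\sqrt j\,\max_i|\langle u,Ju_i\rangle|.$$
As above, each $\langle u,Ju_i\rangle$ is centred Gaussian of variance $1/N$. It exceeds $cL/\sqrt k$ in modulus with probability at most $2e^{-c^2NL^2/2k}$. We conclude with a $\frac14$-net of sparse unit vectors, which has $e^{O(NL/k)}$ elements.
\end{proof}

\subsection{Extension of regular arcs}

\begin{Proposition}\label{extend}
With high probability, every regular arc is extendable on some interval.
\end{Proposition}
\begin{proof}
Fix $\beta>1$ with $\alpha\beta^2<1-\gamma$, and assume the conclusions of Proposition \ref{model} and Lemma \ref{powers}. Cut $[-1,1]$ into $2M$ equal intervals and keep every other one. If the arc is extendable on none of them, choose in each one two tracks which witness the failure. Proposition \ref{model} provides $\Pi,G,E$ for these $2M$ tracks, and $\|E\|\le5$.

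We study the family $(X_p)_{p\le M}$ of first tracks; the family of second tracks is treated in the same way. Set $Z_p=G\Pi P_p$ and $e_p=EP_p$, so that $X_p=Z_p+e_p+O(1/N)$ for $t\ge L$. For a family $Y=(Y_p)$ of vectors, set
$$\|Y\|_2^2=\frac1M\sum_p\|Y_p\|^2,\qquad\|Y\|_\op^2=\sup_{\|u\|\le1}\frac1M\sum_p\langle u,Y_p\rangle^2\le\max_p\frac1M\sum_{p'}|\langle Y_p,Y_{p'}\rangle|.$$
Pairs of vectors are treated componentwise. Multiplying the $Y_p$ by scalars of modulus at most one increases neither norm. Moreover $\|Y\|_\op\le\|Y\|_2$ and
\begin{equation}\label{hs}
\|EY\|_2\le\sqrt\rho\,\|Y\|_\op,\qquad\Big|\frac1M\sum_p\langle EY_p,Y'_p\rangle\Big|\le\sqrt\rho\,\|Y\|_2\|Y'\|_\op.
\end{equation}

\emph{Step 1: stopping rules.} Define $t_0<t_1$ in $[L,T/4]$ by $\ell e^{\lambda t_0}=N^{1/40}$ and $\ell e^{\lambda t_1}=N^{1/20}$. The parameters of $X_p$ and $X_{p'}$ are at distance at least $|p-p'|/M$. By Proposition \ref{split} and regularity, $\|P(t)\|_\op\le N^{-c}$ on $[t_0,T]$, with $c$ independent of $\kappa$. For $\kappa$ small, (\ref{hs}) gives $\|e(t)\|_2\le N^{-c/2}$ there. We discard the indices $p$ for which $\|e_p\|\ge L^{-7}$ somewhere on $[t_0,T/2]$. As $e_p$ is $C$-Lipschitz in time, Markov's inequality on a grid shows that there are $o(M)$ of them.

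For $t\ge T/2$, set
$$\mu(t)=k^2\delta^{3/2}+\sqrt\delta\,e^{-\gamma(t-T/2)}.$$
We stop the index $p$ at the first $t\in[T/2,3T]$ at which one of the following occurs:
\begin{enumerate}
\item $\|e_p(t)\|\ge k\mu(t)$;
\item $\|w_p(t)\|\ge2$;
\item $t\ge T$ and $|\langle x_p(t),x_s(t')\rangle|\ge L^{-5}$ for some $s\in[-1,1]$ and $t'\le t_1$.
\end{enumerate}
An index is \emph{alive} if it is neither discarded nor stopped. In norms of families at time $t$, the other indices are replaced by zero.

\emph{Step 2: Gram matrices of live tracks.} We have $k\mu\le L^{-7}$, and $k\mu\le\delta^{5/4}$ after time $3T/4$. By Lemma \ref{defect}, any two live tracks, from either family, have
\begin{equation}\label{def2}
\text{defect}\le L^{-5}\ \text{ if }t\wedge t'\ge t_1,\qquad\text{defect}=o(\delta)\ \text{ if }t\wedge t'\ge7T/8.
\end{equation}
For one live track, regularity and rule 3 give $|Q_{11}-\Delta|\le L^{-3}$ on $\cP(t_1,T)$. Proposition \ref{single} then gives
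\begin{equation}\label{self}
Q_{11}-\Delta=O(L^{-3})\ \text{everywhere},\qquad Q-\diag(\Delta,a\psi)=O(L^{-4})\ \text{ if }t\wedge t'\ge T,
\end{equation}
where $a=a(T)=1+o(1)$. In particular, rule 2 is never used.

Take two distinct live indices. By Proposition \ref{split} and rule 3, $Q_{11}=o(1)$ on the part of $\cP(t_1,T)$ where $t\vee t'\ge T/2$. Outside $\cP(t_1,T)$, we have $|Q_{11}|\le\alpha\sup|Q_{11}|+o(1)$ by (\ref{def2}) and Proposition \ref{far}, as long as this supremum, taken outside $\cP(t_1,T)$ up to the current time, is at most $\eta_0$. By continuity, $Q_{11}=o(1)$ there too. Proposition \ref{split} for $t\le T$, and Proposition \ref{far} started from $7T/8$ for $t\ge T$, now yield
\begin{equation}\label{cross}
|\langle P_p(t),P_{p'}(t)\rangle|\le C\delta\qquad(p\ne p',\ t\ge T/2).
\end{equation}

\emph{Step 3: decomposition of the nonlinearity.} Let $\mathsf A_p(t)$ be the mean of $D\Phi$ under the centred Gaussian law whose covariance is the Gram matrix of $\Pi P_p(t)$. By Step 2, $\mathsf A_p=\alpha\,\mathrm{Id}+o(1)$. Set $\Psi_p(z)=\Phi(z)-\mathsf A_pz$ and $B_p=\Psi_p(Z_p+e_p)-\Psi_p(Z_p)$. Then
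$$\dot P_p=(\mathsf A_pJ-\Lambda)P_p+\Psi_p(Z_p)+B_p+O(N^{-1/2}).$$
As $\Phi$ is odd, the Hermite expansion of $\Psi_p$ starts in degree $3$ and that of $D\Psi_p$ in degree $2$. Let $h_p$ denote any fixed entry of $D\Psi_p(Z_p)$. Mehler's formula, (\ref{cross}) and normality give, for $p\ne p'$,
$$|\langle\Psi_p(Z_p),\Psi_{p'}(Z_{p'})\rangle|\le C\delta^3,\qquad|\langle h_p,h_{p'}\rangle|\le C\delta^2.$$
Hence $\|\Psi(Z)\|_\op\le C\delta^{3/2}$. Next, let $\max_i|u_i|\le1$ and $\frac1M\sum c_p^2\le1$. Multiplication by $u$ is a contraction, so
$$\Big|\frac1M\sum_pc_p\langle uh_p,EP_p\rangle\Big|\le\sqrt\rho\,\Big\|\frac1M\sum_pc_p\,h_p\otimes P_p\Big\|_{\rm HS}\le C\sqrt\rho\,\delta^{3/2}.$$
The last bound holds because the Gram matrix of the $h_p\otimes P_p$ has off-diagonal entries at most $C\delta^3$. With (\ref{taylor}) and rule 1, the operator $\mathsf B:u\mapsto(M^{-1/2}\langle u,B_p\rangle)_p$ from $\ell^\infty$ to $\ell^2$ therefore satisfies
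$$\|\mathsf B\|\le C(\sqrt\rho\,\delta^{3/2}+Lk^2\mu^2+\delta^3)=o(\mu/\sqrt k).$$

The little Grothendieck theorem \cite[\S5]{Pi} provides a probability vector $(\nu_i)$ such that $|\mathsf Bu|^2\le\frac\pi2\|\mathsf B\|^2\sum\nu_iu_i^2$ for all $u$. The set $S=S(t)=\{i:\nu_i>k/N\}$ has at most $N/k$ elements, and $\|(1-\Pi_S)B\|_\op\le C\sqrt k\|\mathsf B\|$. Such a set can be chosen measurably in $t$. We have obtained
\begin{equation}\label{ode}
\dot P_p=(\mathsf A_pJ-\Lambda)P_p+f_p+\sigma_p,\qquad\|f\|_\op\le\mu,\qquad\sigma_p=\Pi_SB_p.
\end{equation}

\emph{Step 4: the sparse term.} Write $P=P^0+P^1$, where $P^1$ is the response of (\ref{ode}) to $\sigma$ with $P^1(T/2)=0$. The propagator of (\ref{ode}) from $u$ to $t$ is $\sum_jc_{p,j}(t,u)J^j$, whose $2\times2$ coefficients have operator norm at most $e^{-(t-u)}(\alpha\beta(t-u))^j/j!$. Set $b=\sup_t\|\sigma(t)\|_2/\mu(t)$. We have $\mu(u)\le e^{\gamma(t-u)}\mu(t)$ for $u\le t$, and $\|P(T/2)\|_\op\le C\sqrt\delta$. Lemma \ref{powers} thus gives
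$$\|P^0\|_\op\le C\mu,\qquad\|P^1\|_2\le Cb\mu,$$
$$\|\Pi_SJP^1\|_2\le Cb\mu\sum_{j\ge0}\Big(\frac{\alpha\beta}{1-\gamma}\Big)^j\min\Big(\beta^j,\frac{4^jL}{\sqrt k}\Big)\le N^{-c}b\mu.$$
Since $(1-\Pi)P=O(1/N)$, we have
$$EP^1=JP^1-G\Pi P^1+J(1-\Pi)P^0+O(1/N).$$
Take the scalar product with $\Pi_SEP^1$ and average over $p$. We use (\ref{flat}) for the second term and the second inequality of (\ref{hs}) for the third, and get
$$\|\Pi_SEP^1\|_2\le N^{-c}b\mu+C(\sqrt\rho\,b)^{1/2}\mu+O(1/N).$$
On the other hand, $\|\sigma\|_2\le CL\|\Pi_Se\|_2+C\delta^3$ by (\ref{taylor}), and $\|EP^0\|_2\le C\sqrt\rho\,\mu$. Hence $b\le CL(\sqrt\rho+N^{-c}b+(\sqrt\rho\,b)^{1/2})$, that is $b\le CL^2\sqrt\rho$. By (\ref{ode}), $\dot P^0$ and $\dot P^1$ obey the same bounds as $P^0$ and $P^1$. Therefore
\begin{equation}\label{final}
\|P\|_\op+\|e\|_2+\|\dot e\|_2\le CL^2\sqrt\rho\,\mu.
\end{equation}

\emph{Step 5: few indices are stopped.} Integrate the derivative of $\|e_p\|^2/\mu^2$ up to the stopping time and average over $p$. By (\ref{final}), and (\ref{hs}) at time $T/2$, rule 1 stops a fraction at most $CTL^4\rho/k^2=o(1)$ of the indices.

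The set $\{x_s(t'):s\in[-1,1],\,t'\le t_1\}$ has an $L^{-6}$-net with $N^{1/20}L^{O(1)}$ points. An index stopped by rule 3 has, at the preceding time of a grid of mesh $L^{-6}$, a scalar product of size at least $L^{-5}/2$ with one of them. By (\ref{final}), $\|x\|_\op\le\delta$ at these times. Rule 3 thus stops a fraction at most $N^{1/20}L^{O(1)}\delta^2=o(1)$.

In some interval, both chosen tracks are therefore alive at time $3T$. By (\ref{def2}) and (\ref{self}) they satisfy (E1)--(E3), a contradiction.
\end{proof}

\begin{Lemma}\label{rescale}
Let an arc be extendable on an interval with centre $s_0$. Let $O$ be the upper triangular matrix with positive diagonal such that $V_{s_0}(2T)O$ is an isometry. Then $\|O\|\le2$, and
$$\tilde x_{\tilde s}=x_s(2T),\qquad\tilde V_{\tilde s}=V_s(2T)O,\qquad\text{where }s=s_0+O_{11}e^{-2\lambda T}\tilde s,$$
define a regular arc.
\end{Lemma}
\begin{proof}
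The bound on $O$ follows from (E2). Cut $[0,2T]$ into $O(1)$ steps of length $h\asymp L$, so short that solutions of the linearized equation grow by a factor at most $N$ in one step, as long as $|\operatorname{Im}x_i|\le1$ for all $i$. Set
$$r_j=\min\big(10^{-j}/2M,\ N^{-4}e^{-\lambda jh}/\ell\big).$$
Assume that $x_s(jh)$ and $V_s(jh)$ are holomorphic for $|s-s_0|<r_j$, with $\|V_s(jh)\|\le N$. This holds for $j=0$. Since $\partial_sx_s(t)=\ell e^{\lambda t}V_s(t)\mathbf e_1$, we have $\|x_s-x_{s_0}\|\le N^{-2}$ during the next step. The solutions thus remain holomorphic, with $\|V_s\|\le N^2$. On the real diameter, $\|V_s\|\le C$ by (E1). The two-constants theorem on each half-disc gives $\|V_s\|\le CN^{1/2}$ for $|s-s_0|\le r_j/10$. As $r_{j+1}\le r_j/10$, the induction continues.

The last radius is $N^{2A-4}e^{-2\lambda T}\ge2N^Ae^{-2\lambda T}$, and $q\le2g^2$, so the formulas define an arc. By Cauchy's estimates, its tracks have $\|w(0)\|=1+O(1/N)$. Then (E2) gives $|Q-\diag(\Delta,\psi)|\le L^{-3}$. The matrix $O$ multiplies defects by at most $4$, and the change of time origin alters them by $O(1/N)$ on $[L,T]^2$. So (E3) completes the proof.
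\end{proof}

\subsection{The first arc}

\begin{Proposition}\label{first}
With high probability, there are a linear map $V$ and a nonempty open set $\Omega\subset\R^N$ such that, for every $y\in\Omega$, the arc $(y+\ell sV\mathbf e_1,V)$ is extendable on some interval.
\end{Proposition}
\begin{proof}
We prepare an initial condition by driving the network with an auxiliary Gaussian process, which is switched off at time $0$. Let $\cK_0$ be the convolution with $e^{-t-t'}\mathbf 1_{t,t'\ge0}$ on $\R^2$.

Fix a small constant $\eta$, and then $\eta'\ll\eta$. Set $\tilde\Delta=\Delta+\eta'e^{-|\tau|}$, and let $\tilde F(\tau)$ be $\E\varphi(\cZ)\varphi(\cZ')$ for the variance $\tilde\Delta(0)$ and the covariance $\tilde\Delta(\tau)$. The difference $\tilde F-F(\Delta)$ and its derivative have $L^1$ norm at most $C\eta'$. Therefore, with $r=1-\eta$, the Fourier transform of $\tilde\Delta-\tilde\Delta''-r^2\tilde F$ is at least
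$$(1-r^2)(1+\xi^2)\hat\Delta(\xi)+2\eta'-\frac{C\eta'}{1+|\xi|}.$$
Since $\hat\Delta>0$ by Lemma \ref{pd} below, this is at least $\eta'$ when $\eta'$ is small.

Let $R$ be a large constant. Let $\vartheta$ increase affinely from $0$ to $\pi/2$ on $[-2R,-R]$ and be constant on both sides, and set $\chi=r\sin\vartheta$. As quadratic forms on $L^2(\R)$,
$$\chi(t)\chi(t')\tilde F\le r^2\cos(\vartheta(t)-\vartheta(t'))\tilde F\le r^2\tilde F+CR^{-2}\,\mathrm{Id}.$$
As $\tilde\Delta=\cK_0(\tilde\Delta-\tilde\Delta'')$, the kernel $\Sigma=\tilde\Delta-\cK_0[(\chi\otimes\chi)\tilde F]$ is a covariance for large $R$. Moreover $\Sigma(t,t)\le C\eta$ for $t\ge-R/2$.

Let $\zeta$ be a process on $[-2R,0]$ whose coordinates are independent Gaussian processes of covariance $\Sigma$, frozen between the points of a grid of mesh $\asymp N^{-1/2}$. For $t>0$, set $\zeta(t)=e^{-t}\zeta(0)$ and redefine $\chi(t)=1$. Define $x$ by
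$$x(t)=\zeta(t)+J\int_{-2R}^te^{-(t-u)}\chi(u)\varphi(x(u))\,du.$$
It solves (\ref{scs}) for $t\ge0$. Let $V$ be $a_0^{-1/2}$ times a standard Gaussian $N\times k$ matrix, where $a_0$ is given by Lemma \ref{linear} below. We take $\zeta,V,J$ independent, and consider the arc $(x(T)+\ell sV\mathbf e_1,V)$. We append its tracks to the path $(x,0)$ at time $T$ and follow them up to time $4T$. The jump of $x$ at time $T$ is $O(\ell)$, and affects none of the continuity arguments below.

Run the algorithm of Proposition \ref{model} on two such paths, and add to the vectors $Ju_j$ the $O(\sqrt N)$ standard Gaussian vectors which define $\zeta$ and $V$. By Lemma \ref{normal}, the resulting matrix is itself normal, simultaneously for a net of $e^{O(kL)}$ pairs of parameters $(s,\xi)$. The proof of Lemma \ref{defect} then gives, for all pairs and as long as they are bounded,
\begin{align}
Q_{11}&=\langle\zeta(t),\zeta(t')\rangle+\cK_0[(\chi\otimes\chi)\cF_{11}]+O(\delta^3),\label{s1}\\
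Q&=\cK\cF+\diag\big(0,a_0^{-1}(\xi\cdot\xi')f_0(t-T,t'-T)\big)+O(\delta^3)\quad\text{if }t\wedge t'\ge L,\label{s2}
\end{align}
where $f_0=e^{-(1+\lambda)(t+t')}\mathbf 1_{t,t'\ge0}$. It gives (E3) as well.

Now consider one path. By (\ref{s1}) and Gronwall's lemma, $Q_{11}=\tilde\Delta+o(1)$ on $[-2R,0]^2$. Suppose that $|Q_{11}-\Delta|\le\eta_0/2$ up to some time. For $t\ge0$ and $t'\le-R/2$, equation (\ref{s1}) and Proposition \ref{far} give
$$|Q_{11}|\le C\sqrt\eta+Ce^{-cR}+\alpha\sup|Q_{11}|,$$
the supremum being over the same region. Hence $|Q_{11}-\Delta|\le C\sqrt\eta$ on $\cP(-R/2,0)$ when $R$ is large. Elsewhere, (\ref{s1}) is the mean-field equation up to $C\sqrt\eta$. By Proposition \ref{single}(a) and continuity, $|Q_{11}-\Delta|\le C\sqrt\eta<\eta_0/2$ at all times.

We can thus apply the proof of Proposition \ref{single}(b) to (\ref{s2}), with $t_1=L$. After time $T$, it gives $Q_{11}-\Delta=O(\delta^3)$ and $Q_{21}=O(\delta^3)$. It also gives $Q_{22}=a_0^{-1}u_0(t-T,t'-T)+O(\delta^3T)$, where $u_0$ is the function of Lemma \ref{linear}. Hence $w$ does stay bounded, and (E1) and (E2) hold with $a=1$. All inequalities hold with room to spare, so they persist for $y$ close to $x(T)$.
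\end{proof}

\subsection{Proofs of Theorems \ref{one}, \ref{two} and \ref{four}}

By Theorem \ref{three}, it suffices to prove Theorem \ref{four}. Start from one of the arcs of Proposition \ref{first}, and apply Lemma \ref{rescale} and Proposition \ref{extend} alternately. We get nested compact parameter intervals, hence a point $x$ whose image at time $2jT$ lies in the extendable part of the $j$-th arc for every $j$. Condition (E1) on the overlapping intervals $[2jT,2jT+3T]$ gives the first assertion of Theorem \ref{two}.

If $O_1,O_2,\dots$ are the successive matrices of Lemma \ref{rescale}, then
$$e^{-2j\lambda T}D\Theta^{2jT}(x)\,VO_1\cdots O_j$$
has all its singular values at least $1/2$. Hence $s_k(D\Theta^t(x))\ge c_Ne^{(\lambda-1/L)t}$ for all $t\ge0$, where $c_N>0$ does not depend on $t$ or $y$. Each of the parallel segments through $\Omega$ contains such a point. These points thus project onto a set with nonempty interior in a hyperplane, which gives the dimension bound of Theorem \ref{two}.

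The second derivative of $\Theta^t$ is at most $C_Ne^{Ct}$, with $C$ independent of $N$. The lower bound on $s_k$ therefore persists, up to a factor $2$, on a piece of length $c'_Ne^{-Ct}$ of each segment. By Fubini's theorem, the graph of $\Theta^t$ over the ball $\|x\|\le3g$ has $N$-dimensional volume at least
$$\int s_k(D\Theta^t(x))^k\,dx\ge c''_N\,e^{(k(\lambda-1/L)-C)t}.$$

Yomdin's theorem \cite{Yo} states that, for a $C^\infty$ self-map of a compact manifold, the volume of the iterates of a smooth disc grows at an exponential rate at most the topological entropy. Cut off the vector field outside a large ball and view it on a torus. The only new ergodic measures are fixed points, so the entropy is unchanged. Applying the theorem to $\mathrm{Id}\times\Theta^1$ and the diagonal, we get $h_{\rm top}\ge k(\lambda-1/L)-C$. Finally, $\Theta^1$ is $e^{3g}$-Lipschitz, so $h_{\rm top}\le3gN$. \qed

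\section{Stability of the mean-field equations}\label{mf}

\subsection{The stationary solution}

\begin{Lemma}\label{pd}
The Fourier transform of $\Delta$ is everywhere positive.
\end{Lemma}
\begin{proof}
The function $y=\Delta(\cdot/\varepsilon)/q$ is the even decaying solution, with $y(0)=1$, of
$$y-y''=\sum_{j\ge3}b_jy^j,\qquad b_j\ge0,\qquad\sum\frac{2b_j}{j+1}=1.$$
With a suitable normalization, $(1+\xi^2)\hat y=\sum b_j\hat y^{*j}$. If $\hat y\ge0$, the set $\{\hat y>0\}$ is a neighbourhood of $0$ which is stable under $j$-fold sums for some $j\ge3$, so it is $\R$.

It remains to prove $\hat y\ge0$. By approximation, we may restrict to the simplex of sequences $(b_j)$ with a given finite support, containing $3$. On it, $\hat y$ varies continuously in $L^1\cap L^\infty$. The condition $\hat y\ge0$ is closed, and it holds for the cubic equation, where $y=\sech$. Near a point where it holds, $\hat y>0$ on any prescribed interval $[-\xi_0,\xi_0]$. The equation then gives $\|\hat y_-\|_1\le C\xi_0^{-2}\|\hat y_-\|_1$, where $C$ depends only on the simplex. So $\hat y_-=0$ and the condition is open. The simplex being connected, the result follows.
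\end{proof}

\subsection{The linearized equations}

Let $\cK_{\nu\nu'}$ be the convolution with $e^{-(1+\nu)t-(1+\nu')t'}\mathbf 1_{t,t'\ge0}$ on $\R^2$. We have $\Delta=\cK_{00}F(\Delta)$ and $\psi=\cK_{\lambda\lambda}(U\psi)$. By Gaussian integration by parts, the linearized equations for $Q_{11}$, $Q_{21}$ and $Q_{22}$ involve respectively
\begin{align*}
\cL_1u&=\cK_{00}\big[Uu-\tfrac12W\cdot(u(t,t)+u(t',t'))\big]\quad(u\text{ symmetric}),\\
\cL_2u&=\cK_{\lambda0}\big[Uu-W\cdot u(t,t)\big],\qquad\qquad\cL_3u=\cK_{\lambda\lambda}[Uu].
\end{align*}

\begin{Lemma}\label{linear}
Let $\gamma$ be small and $\omega>0$ be any function such that $\log\omega$ is $\gamma$-Lipschitz for the maximum norm. Let $u$ be bounded on $]-\infty,t_+]^2$, vanish for $t\vee t'<t_-$, and satisfy $|u-\cL_iu|\le\omega$. If $i=1$ or $2$, then $|u|\le C\omega$. If $i=3$, then
$$|u-a(t\vee t')\psi|\le C\omega,\qquad\text{with }a(t_-)=0\text{ and }|a'(t)|\le C\omega(t,t).$$
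Moreover, $u_0=\sum_{j\ge0}\cL_3^jf_0$ satisfies $|u_0-a_0\psi|\le Ce^{-\gamma(t\vee t')}$ for some $a_0>0$.
\end{Lemma}
\begin{proof}
Write $\cL_i=\cK_{\nu\nu'}(\alpha^2+\mathcal V)$, so that the coefficients of $\mathcal V$ are $O(\Delta)$. The operator $\mathcal G=\sum_{j\ge0}\alpha^{2j}\cK_{\nu\nu'}^{j+1}$ is the convolution with a positive kernel having exponential moments. Set $\cA=\mathcal{GV}$. Let $f=u-\cL_iu$, extended by zero, and $\tilde f=f+\alpha^2\mathcal Gf$. Then $|\tilde f|\le C\omega$ and
$$u=\tilde f+(1-\cA)^{-1}\cA\tilde f.$$
Use the coordinates $\bar t=t\vee t'$ and $\tau$. For a small $\gamma_0\ge2\gamma$, let $\mathcal B$ be the space of continuous functions $h(\tau)$ with $e^{\gamma_0|\tau|}h$ bounded, taken even if $i=1$. Then $\|\cA\tilde f(\bar t)\|_{\mathcal B}\le C\omega(\bar t,\bar t)$, and $\cA$ is a causal convolution in $\bar t$ on $\mathcal B$-valued functions.

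To compute its Laplace symbol $\hat\cA(z)$, write
$$e^{z\bar t}h(\tau)=e^{-\nu t-\nu't'}e^{p(t+t')}v(\tau),\qquad2p=z+\nu+\nu'.$$
On $v$, the operator $\mathcal G$ acts by convolution with $e^{-m|\tau|}/2m$, where
$$m=\sqrt{(1+p)^2-\alpha^2},\qquad\Re m\ge\Re p+1-\alpha.$$
For $\Re z\ge-\gamma_0$, the function $\log|v/h|$ is $(\Re p+\gamma_0)$-Lipschitz. On this half-plane, $\hat\cA(z)$ is therefore holomorphic, compact, and of norm $O(1/(1+|z|))$.

Let $\Re z\ge0$. An element of the kernel of $1-\hat\cA(z)$ gives $v=O(e^{|\tau|\Re p})$ such that $(H+p^2+2p)v$ equals
$$-v(0)W\cosh p\tau\quad(i=1),\qquad-v(0)We^{p\tau}\quad(i=2),\qquad0\quad(i=3).$$
For $i=1$, condition (S) gives $v=0$. For $i=2$, it shows that the even part of $v$ vanishes. In the last two cases $v$ thus solves the homogeneous equation, and it decays because $\Re m>\Re p$. For $i=2$ we have $\Re p>0$, so $-(p^2+2p)\notin[0,\infty[$. As $H\ge0$ on odd functions, $v=0$. For $i=3$ we have $\Re p\ge\lambda$, which leaves only $z=0$ and $v\in\mathbb C\psi$. There, $(1-\hat\cA)^{-1}$ acts on $v$ as $1+(H+p^2+2p)^{-1}\mathcal V$. It has a simple pole, whose residue $\mathcal R_0$ has image $\mathbb C\psi$. Set $\mathcal R_0=0$ for $i=1,2$.

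By the analytic Fredholm theorem, there is no other pole in $\Re z\ge-2\gamma$ if $\gamma$ is small. Write $(1-\cA)^{-1}=1+\cA+\mathcal R$. The symbol of $\mathcal R$ is $O(|z|^{-2})$ at infinity. Shifting the contour in the inversion formula, we find that its kernel is $\mathcal R_0+O(e^{-2\gamma\bar t})$ for $\bar t\ge0$. This proves the estimates, with $a'(\bar t)\psi=\mathcal R_0\cA\tilde f(\bar t)$.

The choice $\omega=e^{-\gamma\bar t}$ gives the convergence of $u_0\ge0$ to some $a_0\psi$. Finally, $U\psi$ is fixed by the adjoint of $\cL_3$, so $\iint U\psi\,\cL_3^jf_0$ is positive and independent of $j$. Hence $\iint U\psi\,u_0=\infty$, which forces $a_0>0$.
\end{proof}

\subsection{One orbit}

\begin{proof}[Proof of Proposition \ref{single}]
(a) Extend $u=Q_{11}-\Delta$ by zero where $t\wedge t'<t_-$. The set $\cP=\cP(t_1,t_2)$ is stable under decreasing either time. On it, $\cL_1u$ only involves values of $u$ on $\cP$, and diagonal values multiplied by values of $W$ at lags at least $t_2-t_1$. Thus $|u-\cL_1u|\le C\eta$ on $\cP$. Outside $\cP$, Taylor's formula gives $|u-\cL_1u|\le C\eta+C\sup|u|^2$. Here the part of $\cK_{00}F(\Delta)$ coming from times before $t_-$ is at most $Ce^{-\gamma(t_2-t_-)}\le C\eta$. Lemma \ref{linear} with a constant weight gives $\sup|u|\le C\eta+C\sup|u|^2$ up to any time. We conclude by continuity in this time.

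(b) Extend $u=Q_{11}-\Delta$, $Q_{21}$ and $Q_{22}$ by zero where $t\wedge t'<t_1$. The weight (\ref{omega}) is at least $1$ there. It satisfies $\cK_{\nu\nu'}\omega\le C\omega$, and both $\omega(t,t)$ and $\omega(t',t')$ are at most $\omega(t,t')$. If $b=\sup|u|/\omega$, Taylor's formula thus gives $|u-\cL_1u|\le C(1+\eta_0b)\omega$. By Lemma \ref{linear}, $b\le C$ when $\eta_0$ is small. Next,
\begin{equation}\label{f21}
\cF_{21}=Q_{21}\,\E\varphi'(\cZ_1)\varphi'(\cZ'_1)+\langle w(t),x(t)\rangle\,\E\varphi''(\cZ_1)\varphi(\cZ'_1).
\end{equation}
The two expectations are within $C\omega$ of $U$ and $-W$. Hence $|Q_{21}-\cL_2Q_{21}|\le C\omega$, and $|Q_{21}|\le C\omega$. Likewise, $\cF_{22}$ equals $Q_{22}\E\varphi'(\cZ_1)\varphi'(\cZ'_1)$ plus terms which are quadratic in the scalar products between a $w$ and an $x$. So $|Q_{22}-\cL_3Q_{22}|\le C\omega$, and Lemma \ref{linear} completes the proof.
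\end{proof}

\subsection{Two orbits}

\begin{proof}[Proof of Proposition \ref{far}]
We have $\E\varphi'(\cZ_1)\varphi'(\cZ'_1)=\alpha^2+O(\eta_0)$. This is the derivative of $\cF_{11}$ with respect to $Q_{11}$, which gives the first assertion since $\alpha^2<\alpha$. As $\varphi$ and $\varphi''$ are odd, the expectation of a product of one of them at $\cZ_1$ and one at $\cZ'_1$ is $O(|Q_{11}|)$. In (\ref{f21}) and in the analogous formulas for $\cF_{12}$ and $\cF_{22}$, all terms but the first are therefore $O(\eta_0|Q|)$. So $|\cF|\le\alpha|Q|$, and on the square
$$|Q|\le\alpha\,\cK_{00}\big[|Q|\mathbf 1_{t\wedge t'\ge t_1}\big]+\eta+Ce^{-(t\wedge t'-t_1)}.$$
For $\gamma<1-\alpha$, a large multiple of $\eta+e^{-\gamma(t-t_1)}+e^{-\gamma(t'-t_1)}$ is a supersolution of this contracting inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
\emph{Step 1: small distances.} Set $w_\sigma(t)=V_\sigma(t)\mathbf e_1$, so that $\partial_\sigma x_\sigma(t)=\ell e^{\lambda t}w_\sigma(t)$. Consider the tracks $(x_\sigma,w_\sigma)$ and $(x_{\sigma'},w_{\sigma'})$, for $\sigma,\sigma'$ between $s$ and $s'$, at times for which $\bar d=d(t\vee t')\le1$. Since $A$ is large, they agree within $1/N$ up to time $L$. Hence $u=Q_{22}-\psi$ is $O(L^{-3})$ where $t\wedge t'\le L$. Since $\|x_\sigma(t)-x_{\sigma'}(t)\|\le2d(t)$, the entries $Q_{11}-\Delta$, $Q_{12}$ and $Q_{21}$ are $O(L^{-3}+\bar d)$. Extending $u$ by zero to negative times, and taking $\gamma\le\lambda$, we get
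$$|u-\cL_3u|\le C(L^{-3}+\bar d^{\,\gamma/\lambda}).$$
By Lemma \ref{linear}, $|u|\le C\bar d^{\,\gamma/\lambda}+o(1)$. Integrate twice with respect to the parameters, using $\langle x_\sigma(t),w_\sigma(t')\rangle=o(1)$. For the pair $(s,s')$, we obtain
\begin{equation}\label{seed}
\big|Q_{11}-\Delta+\tfrac12d(t)d(t')\psi\big|\le C\bar d^{\,2+\gamma/\lambda}+o(1).
\end{equation}

\emph{Step 2: a family of barriers.} Set $F_3(c)=F(c)-\alpha^2c$. For $r\in[0,1]$ and $c\in[0,q]$, we have $F(rc)\le rF(c)-r(1-r^2)F_3(c)$ and $F'(rc)\le F'(c)$. Let $\Gamma_r=r\Delta+b\theta$, where $0<b\le q$, $\theta$ is small and $r\in[\theta,1-\theta]$. Then
$$\cK_{00}F(\Gamma_r)\le r\Delta-\tfrac\theta2\,\cK_{00}F_3(\Delta)+b\theta\,\cK_{00}U+C\theta^2.$$
The function $\cK_{00}F_3(\Delta)$ is positive, and $\cK_{00}U\to\alpha^2<1$ as $|\tau|\to\infty$. We can thus fix $b$ and $c_0>0$ such that, for all small $\theta$,
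\begin{equation}\label{barrier}
\cK_{00}F(\Gamma_r)\le\Gamma_r-c_0\theta.
\end{equation}

\emph{Step 3: sliding the barrier.} Fix a large constant $R$, then a small constant $d_0$, and define $t_2$ by $d(t_2)=d_0$. Then $t_2\ge2L$. Set $\theta=c_1d_0^2$, where $c_1$ is so small that $\psi/2\ge c_1\Delta$ wherever $\Delta\ge b/2$. As $\psi=O(\Delta)$, (\ref{seed}) gives
$$|Q_{11}|<\Delta+b\theta\ \text{ if }t\vee t'\le t_2,\qquad|Q_{11}|<\Gamma_{1-\theta}\ \text{ if }t_2\le t\vee t'\le t_2+R.$$
Let $r(t)$ equal $1-\theta$ until time $t_2+R$, then decrease at speed $\theta/R$ until it reaches $\theta$, and stay there. We claim that $|Q_{11}|<\Gamma_{r(t\vee t')}$ whenever $t\vee t'\ge t_2$.

Consider a point of equality with $t\vee t'$ minimal. If $t\wedge t'\le L$, the tracks agree within $1/N$ at the earlier time and $|\tau|\ge L$. Then $Q_{11}=o(1)$, which is impossible. Otherwise the mean-field equation gives $|Q_{11}|\le\cK_{00}F(|Q_{11}|\wedge q)+o(1)$. The function $F$ is increasing and Lipschitz, so (\ref{barrier}) bounds this by
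$$\Gamma_{r(t\vee t')}-c_0\theta+C\theta/R+C\theta e^{-R}+o(1).$$
The third term accounts for the variation of $r$, and the fourth for the times before $t_2$. For large $R$ this is again impossible, which proves the claim.

Hence $|Q_{11}|\le2q\theta$ once $d(t\vee t')$ exceeds a constant depending on $\theta$. This is the second assertion. The first one follows from Proposition \ref{far}, started at a time where $d$ equals a large constant.
\end{proof}

\subsection{Stability near the transition}\label{near}

\begin{proof}[Proof of Theorem \ref{three}]
As $g\to1$, we have $q\to0$ and $f_3\to2/3$. The relation $\int_0^qF=q^2/2$ gives $\varepsilon^2\sim q^2/3$. The function $\Delta(y/\varepsilon)/q$ converges to $\sech y$ and is uniformly $O(e^{-|y|})$. Moreover $|\Delta'|\le\varepsilon\Delta$ and
$$U-\alpha^2=(2+o(1))\Delta^2,\qquad W=(2+o(1))\Delta,\qquad|W'|\le C\varepsilon W.$$
In this proof, constants are uniform in $g$.

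Assume that (S) fails for a sequence $g\to1$, with numbers $p$ and solutions $v$. Then $v(0)\ne0$, for otherwise $v$ would solve a homogeneous equation with zero Cauchy data. Let $m=\sqrt{p^2+2p+\varepsilon^2}$, and let $\phi=e^{-m\tau}b(\tau)$ be the solution of $(H+p^2+2p)\phi=0$ with $b(+\infty)=1$. It is given by
\begin{equation}\label{jost}
b'(\tau)=\int_\tau^\infty e^{-2m(\sigma-\tau)}(U(\sigma)-\alpha^2)\,b(\sigma)\,d\sigma.
\end{equation}
Multiply the equation of $v$ by $\phi$ and integrate over $[0,\infty[$. Since $\Re m>\Re p$ and $v'(0)=0$, we get
\begin{equation}\label{secular}
\phi'(0)=\int_0^\infty\phi\,W\cosh p\tau\,d\tau.
\end{equation}
After extracting a subsequence, we are in one of the following two cases.

\emph{First case: $|p|/\varepsilon^2\to\infty$.} Then $|p|\le C|m|$ and
$$\Re(m\pm p)\ge c\min(1,\sqrt{|p|})\gg\varepsilon.$$
For small $p$, this follows from $m\sim\sqrt{2p}$. Away from $0$, it follows from the fact that $|1+p-\sqrt{p^2+2p}|$ stays bounded away from $1$ from below. By (\ref{jost}), $b=1+o(1)$ and $b'=o(\varepsilon)$, so $\phi'(0)=-m(1+o(1))$. One integration by parts shows that the right-hand side of (\ref{secular}) equals
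$$\frac{W(0)}2\Big(\frac{1+o(1)}{m-p}+\frac{1+o(1)}{m+p}\Big)=\frac{m\,W(0)}{2p+\varepsilon^2}\,(1+o(1)).$$
Hence $W(0)/(2p+\varepsilon^2)\to-1$. This is impossible, since this number has positive real part.

\emph{Second case: $p/\varepsilon^2$ converges.} Then $m/\varepsilon\to z$, with $\Re z^2\ge1$ and $|\arg z|\le\pi/4$. By (\ref{jost}), $b$ is uniformly bounded and $\phi(y/\varepsilon)$ converges to the decaying solution of $\phi_0''=(z^2-6\sech^2y)\phi_0$, namely
$$\phi_0(y)=e^{-zy}\,\frac{3\tanh^2y+3z\tanh y+z^2-1}{(z+1)(z+2)}.$$
The left-hand side of (\ref{secular}) is $O(\varepsilon)$, while its right-hand side tends to $2\sqrt3\int_0^\infty\phi_0\sech y\,dy$. Using $\sech'=-\sech\tanh$ and $2\sech\tanh^2=\sech''+\sech$, we compute
$$(z+1)(z+2)\int_0^\infty\phi_0\sech y\,dy=\frac{3z}2-\frac{z^2-1}2\int_0^\infty e^{-zy}\sech y\,dy.$$
Now $|z^2-1|\le|z|^2$, and the last integral has modulus at most $1/\Re z\le\sqrt2/|z|$. The right-hand side therefore has modulus at least $(3-\sqrt2)|z|/2>0$, which contradicts (\ref{secular}).
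\end{proof}

\end{document}
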